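# The sharp thresholds for simple connectivity of random 2-complexes and for collapse of random triangular groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Luria and Peled that the Linial–Meshulam complex $Y_2(n,p)$ has a sharp threshold for simple connectivity at $p=\sqrt{27/(256n)}$. We also show that the random triangular group collapses at $p=c_*n^{-3/2}$, for an explicit algebraic number $c_*=0.01553\ldots$. This proves a conjecture of Antoniuk, Łuczak and Świątkowski. It also proves a stronger conjecture of Antoniuk, Friedgut and Łuczak, except for its hyperbolicity clause, which we disprove.

## 1. Introduction

Throughout, "a.a.s." means with probability tending to 1 as $n\to\infty$.

### Random 2-complexes

The complex $Y_2(n,p)$ has $n$ vertices and all edges, and contains each triangle independently with probability $p$. Babson, Hoffman and Kahle [BHK] proved that it is a.a.s. not simply connected for $p\le n^{-1/2-\varepsilon}$. To my knowledge this is the best previous lower bound on the threshold.

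Their upper bound was improved by Gundert and Wagner [GW], and then by Korándi, Peled and Sudakov [KPS]. Luria and Peled [LP] proved that $Y_2(n,c/\sqrt n)$ is a.a.s. simply connected for every constant
$$c>c_0:=\sqrt{27/256},$$
and conjectured that this is sharp.

**Theorem A.** *If $0<c<c_0$, then $\pi_1(Y_2(n,c/\sqrt n))$ is a.a.s. infinite. Hence $c_0/\sqrt n$ is the sharp threshold for simple connectivity.*

### Random triangular groups

The group $\Gamma(n,p)$ has $n$ generators, and each cyclically reduced word of length three is a relator independently with probability $p$. It passes from infinite hyperbolic to trivial at $p=n^{-3/2+o(1)}$ [Z, O].

Antoniuk, Łuczak and Świątkowski [ALS] proved triviality for $p\ge1.2\,n^{-3/2}$. They conjectured that the group is a.a.s. infinite for $p\le cn^{-3/2}$, for some $c>0$.

Antoniuk, Friedgut and Łuczak [AFL] proved that the group is a.a.s. infinite and hyperbolic for $p=n^{-3/2-\omega/\log^{1/3}n}$ with $\omega\to\infty$. They also showed that collapse has a sharp threshold, without locating it. They conjectured that there is a constant $c>0$ such that the group is a.a.s. infinite and hyperbolic below $(c-\varepsilon)n^{-3/2}$ and trivial above $(c+\varepsilon)n^{-3/2}$.

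Let $z_*=0.2636\ldots$ be the smallest positive root of $(1+4z^2)^3=432z^4$, and put
$$c_*=\frac{z_*}{12\sqrt2}=0.01553\ldots$$

**Theorem B.** *Let $\Gamma=\Gamma(n,p)$, with $p=cn^{-3/2}$ in parts 1–3.*

1. *If $c>c_*$, then $\Gamma$ is a.a.s. trivial.*
2. *If $0<c<c_*$, then a.a.s. the first two generators generate a free group of rank two.*
3. *If $0<c<c_*$, then $\Gamma$ is torsion-free and hyperbolic with probability bounded away from zero. It contains $\mathbb Z^2$, and so is not hyperbolic, with probability at least $1-e^{-6c^2}-o(1)$.*
4. *If $p=o(n^{-3/2})$, then $\Gamma$ is a.a.s. torsion-free and non-elementary hyperbolic.*

### Method and credit

The starting point is the analysis of random semigroups at critical density by Blachar, Greenfeld and Shideler [BGS]. They regard relations as edges of a random graph and show that its giant component becomes an absorbing element. They also suggest enlarging the graph by consequences of the relations when it is too sparse. Giant components were used for non-sharp upper bounds in [ALS, GW].

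We carry out this enlargement for groups, using consequences that have van Kampen diagrams of a large fixed size. This produces a giant component as soon as $c>c_*$.

Most of the work goes into the converse: nothing collapses the group before such diagrams proliferate. The difficulty is that a diagram may repeat relators. Following Ollivier [O], we sort relators by multiplicity. The main new step, Proposition 4, shows that a diagram with short boundary nearly covers surfaces of small genus built from distinct relators. These surfaces can be counted at the planar exponential rate.

Proposition 4 is deterministic and also gives Theorem A. There we borrow the removal of spheres and the use of Euler characteristic from [BHK], and the use of Tutte's enumeration from [LP].

### Quoted results

Besides standard facts about van Kampen diagrams and random graphs, we use the following.

* **(S1)** A $k$-vertex graph of Euler genus at most $g$ has a set of $O(\sqrt{(g+1)k})$ vertices whose removal leaves components with at most $k/2$ vertices [DMW, §§2–3].
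* **(S2)** A $K$-vertex planar graph has a set of $O(K/\sqrt M)$ vertices whose removal leaves components with at most $M$ vertices [LT].
* **(E1)** There are $O(c_0^{-f})$ simple triangulations of the sphere with $f$ faces [T].
* **(E2)** There are $\theta_j=\frac{2^{2j+1}(3j)!!}{(j+2)!\,j!!}$ rooted planar cubic maps with $2j$ vertices, loops and multiple edges allowed [MNS]. In particular, $\Theta(x)=\sum_{j\ge0}\theta_jx^j$ has radius of convergence $1/(12\sqrt3)$.

## 2. Gluings and charts

We work in a 2-complex whose 2-cells, called *cells*, are attached along cyclically reduced paths of length three. Each cell has three *slots* (its sides), and each slot lies over an edge.

Let $S$ be a finite set of cells. The *degree* $d_S(x)$ of an edge $x$ is the number of slots of $S$ over $x$. The *edges of $S$* are those of positive degree, and $E(S)$ is their number. Two cells are adjacent if they share an edge. Connectedness of $S$ refers to this adjacency, and the components of $S$ are called *clusters*.

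Given a set $Z$ of edges, put
$$u(S)=\#\{x\notin Z:d_S(x)=1\},\qquad w(S)=\sum_{x\notin Z}(d_S(x)-2)_+,\qquad y(S)=\sum_{x\in Z}d_S(x).$$
Then
$$u-w-y=2\,\#\{\text{edges of }S\text{ outside }Z\}-3|S|.\tag{1}$$

A *gluing over* a set $R$ of cells consists of finitely many copies of cells of $R$, called *faces*, and a partial matching of their sides. Matched sides must be copies of **different slots over the same edge**. Unmatched sides are *free*. A *gluing of* $S$ uses each cell of $S$ exactly once.

Identifying matched sides gives a compact surface, possibly disconnected or non-orientable. If it has $k$ faces, $b$ free sides and $V$ interior vertices, then it has $b$ boundary vertices, so
$$\chi=V-k/2+b/2.\tag{2}$$
Its *genus* $g$ is the sum of the Euler genera of its components after their boundary circles are capped. The gluing is *planar* if $g=0$. Unmatching a pair deletes an edge of the dual ribbon graph, so it does not increase $g$.

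A *closed surface* is a nonempty connected set $S$ all of whose edges have degree 2. It has a unique gluing without free sides, whose Euler characteristic we denote by $\chi(S)$.

A *chart* of $S$ is a planar gluing of $S$ in which

* sides are matched only over edges of degree 2, and
* every component has a free side.

Let $J(S)$ be the least number of free sides in a chart of $S$. For nonempty $S$ we have $1\le J(S)\le3|S|$, and $J$ is additive over clusters. If disjoint sets $S,S'$ share $j$ edges, unmatching the pairs over those edges gives
$$J(S\cup S')\le J(S)+J(S')+4j.\tag{3}$$

**Lemma 1.** *Suppose $|S|=k\ge1$ and $S$ has a gluing that matches sides only over edges of degree 2. Let this gluing have $b$ free sides, genus $g$, and $s$ components that are spheres. Then*
$$J(S)\le b+2s+O(\sqrt{gk}\,\log 2k).$$

*Proof.* Apply (S1) to the dual graph of each nonplanar component, and free all sides of the separating faces. If these components have sizes $k_i$ and genera $g_i\ge1$, this unmatches $O(\sum\sqrt{g_ik_i})=O(\sqrt{gk})$ pairs. The largest size of a nonplanar component is at least halved, and the genus does not increase. After $O(\log2k)$ rounds the gluing is planar. Finally, unmatch one pair in each sphere. ∎

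A *monogon* is an oriented disc glued from triangles, with exactly one free side and with no triangle matched to itself. Let $a_k$ be the number of monogons with $k$ faces, up to isomorphism.

**Lemma 2.** *The series $\sum a_kz^k=z^3+6z^5+\cdots$ has radius of convergence $z_*$.*

*Proof.* Consider connected planar maps with all degrees 1 or 3 and a distinguished leaf. Give weight $z$ to each trivalent vertex and weight $h$ to each non-distinguished leaf. Let $P(z,h)$ be their generating function, and let $P_0(z,h)$ be that of the loopless ones. By duality, $\sum a_kz^k=P_0(z,0)$.

Replacing each vertex that carries a loop by a leaf gives $P(z,h)=P_0(z,h+z)$. Erasing the distinguished leaf and smoothing its neighbour gives $P(z,0)=z\Theta(z^2)$.

The trees have generating function $s=h+zs^2$. Put $\kappa=1-2zs=\sqrt{1-4zh}$. Every map that is not a tree arises uniquely from a map with no non-distinguished leaf, by attaching a sequence of trees to the left or right along each edge. This multiplies the weight by $1/\kappa$ per edge. The underlying map has $2j+1$ trivalent vertices and $3j+2$ edges, for some $j$. Hence
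$$P(z,h)=s+z\kappa^{-2}\Theta(z^2\kappa^{-3}).$$
Setting $h=-z$, we get
$$\sum a_kz^k=\frac{1-\sqrt{1+4z^2}}{2z}+\frac{z}{1+4z^2}\,\Theta\!\left(\frac{z^2}{(1+4z^2)^{3/2}}\right).$$

The argument of $\Theta$ has positive derivative on $(0,1/\sqrt2)$ and equals $1/(12\sqrt3)$ at $z_*$. By Pringsheim's theorem, $\Theta$ is singular at $1/(12\sqrt3)$. So the right side is analytic along $[0,z_*)$ and singular at $z_*$. Since $a_k\ge0$, Pringsheim's theorem gives the claim. ∎

The *shape* of a chart is its isomorphism type as a surface glued from unlabelled triangles.

**Lemma 3.** *Consider charts with $k$ faces and $J$ free sides.*

(a) *For each $0<\rho<z_*$, they have at most $\rho^{-k}(2k)^{CJ}$ shapes, where $C=C(\rho)$.*

(b) *Those in simplicial complexes have at most $c_0^{-k}(2k)^{CJ}$ shapes, with $C$ absolute.*

*Proof.* A chart has at most $J$ components. Their numbers of faces and free sides can be chosen in $(2k)^{O(J)}$ ways. So it suffices to treat connected charts.

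(a) No face is matched to itself: in an orientable surface this would force its attaching path to backtrack. Attach the three-face monogon to all free sides but one. The result is a monogon with $k+3J-3$ faces, from which the shape is recovered by marking $J-1$ edges. Now use $a_i=O(\rho^{-i})$.

(b) The surface has no loop edges. Two parallel edges lie over the same edge of the complex, so by the degree-2 condition both are free.

Subdivide the free sides one at a time, joining each new midpoint to the opposite vertex of its current triangle. Then cone off each boundary circle. This gives a simple triangulation of the sphere with $k+3J$ faces. The shape is recovered from the ordered list of the at most $2J$ new vertices. Apply (E1). ∎

## 3. An isoperimetric inequality

From now on,
$$\Lambda=\log\log n,\qquad M=\lfloor\log^3n\rfloor,$$
and $\eta,\delta$ are positive parameters with $\eta\asymp1/\log n$ and $\delta\asymp\Lambda/\log n$.

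**Proposition 4.** *Let $n$ be large. Let $R$ be a set of cells and $Z$ a set of edges satisfying the following.*

**(H1)** *Every $S\subseteq R$ with $|S|\le M$ has*
$$u(S)-w(S)-\tfrac12y(S)\ge\eta|S|-\delta J(S).$$

**(H2)** *No closed surface $S\subseteq R$ with $|S|\le M$ and no edge in $Z$ has $\chi(S)\ge0$.*

*Then every planar gluing over $R$ with $K$ faces has at least $\eta K/4$ free sides that do not lie over $Z$.*

*Proof.* Let $D$ be the gluing, and let $\partial$ be its number of free sides not over $Z$. We may assume that all sides over $Z$ are free. We first prove
$$\partial\ge\eta K/2\qquad\text{when }1\le K\le M.\tag{4}$$
For this we may assume $\partial\le\eta K$.

The *multiplicity* of a cell, and of each of its slots, is its number of copies in $D$. For $1\le t\le K$, let $S_t$ be the set of cells of multiplicity at least $t$. Thus $\sum_t|S_t|=K$. Write $u_t,w_t,y_t$ for the parameters of $S_t$, and $\bar u,\bar w,\bar y$ for their sums over $t$. Put $\varepsilon=\Lambda^2/\log n$.

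**Step 1: $\bar u+\bar w+\bar y=O(\varepsilon K)$.**

Fix $x\notin Z$. Order the slots of $S_1$ over $x$ so that their multiplicities are $m_1\ge m_2\ge\cdots$, and pad this list with zeros. Put $W_x=\sum_{i\ge3}m_i$, and let $\partial_x$ count the free sides over $x$. Two copies of the first slot cannot be matched, so
$$m_1-m_2\le W_x+\partial_x.\tag{5}$$
The edge $x$ contributes 1 to $u_t$ exactly when $m_2<t\le m_1$. It contributes $\#\{i\ge3:m_i\ge t\}$ to $w_t$. Hence $\bar w=\sum_xW_x$ and
$$\bar u-\bar w\le\partial.\tag{6}$$

Use the decreasing weights $\omega_t=\sum_{j=t}^K1/j$, with $\omega_{K+1}=0$. They satisfy
$$\sum_{t\le m}\omega_t=m(1+\omega_{m+1}).$$
By (5), the contribution of $x$ to $\sum_t\omega_t(w_t-u_t)$ is therefore at least
$$W_x(1+\omega_{m_2+1})-(m_1-m_2)\,\omega_{m_2+1}\ \ge\ W_x-\omega_1\partial_x.$$
Also $\sum_t\omega_ty_t\ge\bar y$.

On the other hand, (H1) and $J(S)\le3|S|$ give $w_t+y_t/2-u_t\le3\delta|S_t|$. Consequently
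$$\bar w+\bar y/2\le\omega_1(\partial+3\delta K)=O(\varepsilon K),$$
because $\omega_1=O(\Lambda)$. Together with (6), this proves Step 1.

**Step 2: the sets $S_t$ have gluings of total genus $O(\varepsilon K)$.**

Let $\Sigma_t$ be the gluing of $S_t$ that matches the first and second slots over each $x\notin Z$, whenever both are present. It has $b_t=u_t+w_t+y_t$ free sides.

Obtain $D'$ from $D$ by unmatching every pair that involves a third or later slot. At most $\bar w$ pairs are unmatched. So $D'$ has $b'\le\partial+\bar y+2\bar w=O(\varepsilon K)$ free sides. Since $D'$ is planar, $\chi(D')\ge-b'$, and (2) gives
$$V(D')\ge K/2-3b'/2.$$

There is a natural map $D'\to\Sigma_1$. The link of an interior vertex of $D'$ maps to a closed non-backtracking walk in the link of its image $a$. Thus $a$ is interior, and the walk passes through every corner at $a$.

Let $\mu(a)$ be the least multiplicity of a cell having a corner at $a$. That corner has only $\mu(a)$ copies in $D'$, so $a$ has at most $\mu(a)$ interior preimages. Moreover, $a$ is an interior vertex of $\Sigma_t$ for every $t\le\mu(a)$. Hence $\sum_tV(\Sigma_t)\ge V(D')$, and (2) gives
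$$\sum_t\chi(\Sigma_t)\ge-3b'/2.$$

In $\Sigma_t$, at most one pair is matched over each edge. So the cells of a component without boundary form a closed surface with no edge in $Z$. By (H2), such a component has $\chi\le-1$, and its genus is $2-\chi\le-3\chi$. A component with $b\ge1$ free sides has genus at most $1-\chi\le3(b-\chi)$. Therefore
$$\sum_tg(\Sigma_t)\le3\sum_t\bigl(b_t-\chi(\Sigma_t)\bigr)=O(\varepsilon K).$$

**Step 3: proof of (4).**

In $\Sigma_t$, unmatch the at most $w_t$ pairs over edges of degree at least 3. No component is a sphere. Lemma 1 and the Cauchy–Schwarz inequality give
$$\sum_tJ(S_t)\le\sum_t\Bigl(b_t+2w_t+O\bigl(\Lambda\sqrt{g(\Sigma_t)|S_t|}\bigr)\Bigr)=O(\Lambda\sqrt\varepsilon\,K).$$
Now sum (H1) over $t$ and use (6):
$$\partial\ge\bar u-\bar w\ge\eta K-O(\delta\Lambda\sqrt\varepsilon\,K).$$
Since $\delta\Lambda\sqrt\varepsilon=O(\Lambda^3/\log^{3/2}n)=o(\eta)$, this proves (4).

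**Step 4: arbitrary $K$.**

By (S2), we can delete $s=O(K/\sqrt M)=o(\eta K)$ faces so that every remaining component has at most $M$ faces. This frees at most $3s$ sides. Applying (4) to the components gives $\partial+3s\ge\eta(K-s)/2$. Hence $\partial\ge\eta K/4$. ∎

**Corollary 5.** *Let $X$ be a connected complex with cell set $R\sqcup T$. Suppose that $Z$ contains all edges of $T$, and that $(R,Z)$ satisfies (H1) and (H2).*

(a) *A null-homotopic loop with $l$ steps outside $Z$ bounds a van Kampen diagram with at most $4l/\eta$ faces from $R$.*

(b) *Every integral 2-cycle in the universal cover $\widetilde X$ is supported on lifts of cells of $T$.*

*Proof.* (a) In a diagram with fewest faces, no two copies of the same slot meet along an edge, since their faces could be cancelled. The faces from $R$ therefore form a planar gluing. Its free sides not over $Z$ lie on the boundary of the diagram. Apply Proposition 4.

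(b) By the Hurewicz theorem, the cycle is carried by a map $S^2\to\widetilde X$. Represent this map by a spherical picture [BP]: a system of discs in $S^2$ labelled by cells, joined by disjoint arcs labelled by edges. Choose a picture carrying the cycle with fewest discs.

No arc joins two copies of the same slot. Otherwise the two discs would be mirror images, and could be cancelled without changing the cycle. This property survives projection to $X$, because a covering is injective on the slots over any one edge.

The discs over $R$ now form a planar gluing whose free sides all lie over $Z$. By Proposition 4, there are no such discs. ∎

## 4. Proof of Theorem B

Identify relators that differ by rotation or inversion, and use one cell for each class. The edges of the presentation complex are the generators. Cells occur independently with probability at most $6p$. For a cell with three distinct generators, the probability is $(1+o(1))6p$.

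Let $\mathcal R$ be the random set of cells. Put $z=12\sqrt2\,c$, so that $6p=z(2n)^{-3/2}$.

### 4.1. Above the threshold

Write $c=c_1+2\varepsilon$ with $c_1>c_*$ and $\varepsilon>0$. We may assume that the relator set contains three independent random sets of words, with probabilities $c_1n^{-3/2}$, $\varepsilon n^{-3/2}$ and $\varepsilon n^{-3/2}$. Put $z_1=12\sqrt2\,c_1$. By Lemma 2, we can fix $k$ with $a_kz_1^k\ge4/\varepsilon$.

**First round: many trivial generators.** Label the $(3k+1)/2$ edges of a $k$-face monogon by distinct generators, with signs. This gives a set of $k$ distinct cells, which we call a *witness*. A witness forces its *root*, the generator on the free side, to be trivial.

A witness determines its labelled monogon up to orientation. So the number $N$ of witnesses in the first round satisfies
$$\mathbb EN\ge(1+o(1))\tfrac12a_kz_1^k\sqrt{2n}.$$

Put $e(S)=2E(S)-3|S|$. The expected number of first-round sets with at most $2k$ cells and $e\le j$ is $O(n^{j/2})$. A witness has $e=1$. Each nonempty subset of a witness has $e\ge1$, because its degrees are at most 2 and some degree equals 1. If witnesses $S,S'$ share a cell, then
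$$e(S\cup S')\le e(S)+e(S')-e(S\cap S')\le1.$$
Hence $\operatorname{Var}N=O(\sqrt n)$.

Now let $S\ne S'$ be witnesses with the same root. All other edges of $S\cup S'$ have degree at least 2. If $e(S\cup S')\ge1$, then the root has degree 1 and all other edges have degree exactly 2. Connectedness would then force $S=S'$. So $e(S\cup S')\le0$, and the expected number of such pairs is $O(1)$.

By the inequalities of Chebyshev and Markov, a.a.s. the first round makes a set $A$ of $\lceil2\sqrt n/\varepsilon\rceil$ generators trivial.

**Second round: a giant component.** Join generators $x_i,x_j\notin A$, with $i<j$, if the second round contains $ax_ix_j^{-1}$ for some $a\in A$. This is an Erdős–Rényi graph with $n-o(n)$ vertices and edge probability $(2+o(1))/n$. A.a.s. it has a component $\mathcal C$ of linear size. All members of $\mathcal C$ are equal in $\Gamma$.

**Third round: absorption.** For each generator $x$, the third round contains a word $xab^{-1}$ with $a,b\in\mathcal C$, except with probability $e^{-\Omega(\sqrt n)}$. Such a word forces $x=1$. A union bound proves part 1.

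### 4.2. Below the threshold

Fix $\rho$ with $z<\rho<z_*$. The upper bounds below hold uniformly for $p\le cn^{-3/2}$.

**A first-moment bound.** Fix a set $Z$ of generators, and let $Q\ge\max(3k,|Z|)$. Consider the sets $S$ with
$$|S|=k,\qquad J(S)=J,\qquad y(S)=y,\qquad u(S)-w(S)-y(S)=e.$$
Each is specified by the following choices:

* the shape of an optimal chart;
* the at most $y$ edges of the chart that are labelled from $Z$, and their letters;
* which other free sides carry equal generators, and their relative signs;
* a letter for each remaining class of edges.

An interior edge of a chart shares its generator with no other edge. By (1), there are $(3k+e)/2$ classes in the last choice. So Lemma 3(a) gives, for a constant $C$,
$$\sum_S(6p)^{|S|}\le(z/\rho)^k\,Q^{C(J+y)}\,(2n)^{e/2}.\tag{7}$$

Set
$$\eta=\frac{2\log(\rho/z)}{\log2n},\qquad\delta=\frac{2(C+5)\log3M}{\log2n}.$$

**Lemma 6.** *Let $Z$ be deterministic with $|Z|\le3M$. Let $R$ be a random set of cells with $\Pr(S\subseteq R)\le(6p)^{|S|}$ for all $S$. Then (H1) holds with probability $1-O(1/M)$.*

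*Proof.* Take $Q=3M$. The right side of (7) equals
$$Q^{-5(J+y)}(2n)^{(e-\eta k+\delta J+\delta y)/2}.$$
There are $O(Q^4)$ parameter tuples with $1\le k\le M$. So with probability $1-O(1/Q)$, every such $S\subseteq R$ has $e+\delta y\ge\eta k-\delta J$. Since $\delta\le1/2$, this implies (H1). ∎

**The exceptional cells.** Let $T$ be the union of all closed surfaces in $\mathcal R$ with $\chi\ge0$. By Lemma 1, such a surface with $k$ cells has $J=O(\sqrt k\log2k)$. Apply (7) with $Z=\emptyset$, $e=0$ and $Q=3k$. The expected total size of these surfaces is at most
$$\mu(z)=\sum_{k\ge1}(z/\rho)^k\exp\bigl(C'\sqrt k\log^22k\bigr)<\infty.\tag{8}$$
So a.a.s. $|T|\le\Lambda$. By symmetry, a.a.s. neither $x_1$ nor $x_2$ is an edge of $T$.

Let $R=\mathcal R\setminus T$, and let $Z$ consist of $x_1,x_2$ and the edges of $T$. Then (H2) holds by construction.

For a possible value $T_0$ of $T$, the event $\{T=T_0\}$ is the intersection of $\{T_0\subseteq\mathcal R\}$ with a decreasing event depending on the other cells. Harris's inequality gives
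$$\Pr(S\subseteq R\mid T=T_0)\le(6p)^{|S|}.$$
Applying Lemma 6 conditionally on $T$ shows that (H1) holds a.a.s.

By Corollary 5(a) with $l=0$, a word in $Z$ that is trivial in $\Gamma$ is a consequence of $T$ alone. Thus a.a.s.
$$H=\langle Z\mid T\rangle\quad\text{embeds in }\Gamma.$$
A.a.s. the free group on $x_1,x_2$ is a free factor of $H$. This proves part 2.

**Hyperbolicity.** Suppose that $T=\emptyset$ and (H1) holds. Corollary 5(a) is then a linear isoperimetric inequality, so $\Gamma$ is hyperbolic. By Corollary 5(b), the presentation complex is aspherical, so $\Gamma$ is torsion-free.

Harris's inequality and (8) give $\Pr(T=\emptyset)\ge e^{-2\mu(z)}$. This proves the first assertion of part 3. With $\rho$ fixed, $\mu(z)\to0$ as $z\to0$. So $T$ is a.a.s. empty when $p=o(n^{-3/2})$. Together with the free subgroup found above, this proves part 4.

**Failure of hyperbolicity.** For $i<j<l$, the cells $x_ix_jx_l$ and $x_ix_lx_j$ form a torus and present $\mathbb Z^2$. These pairs occur independently for different triples. At least one occurs with probability
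$$1-\bigl(1-(36+o(1))p^2\bigr)^{\binom n3}=1-e^{-6c^2}+o(1).$$

Apply Lemma 6 to $\mathcal R$ with $Z=\emptyset$, and take $S=T$. Since $u(T)=0$, a.a.s. $w(T)\le3\delta\Lambda<1$. So every edge of $T$ has degree 2, and such a torus shares no generator with the rest of $T$. Then $\mathbb Z^2$ is a free factor of $H$ and embeds in $\Gamma$. This completes the proof of Theorem B. ∎

## 5. Proof of Theorem A

Let $Y=Y_2(n,c/\sqrt n)$ with $c<c_0$. We identify a subcomplex containing all edges with its set of cells. For a set $S$ of cells with $v(S)$ vertices, put
$$\xi(S)=2v(S)-|S|.$$
First moments control $\xi$, whereas (H1) concerns edges. We pass from one to the other using Euler characteristic, after setting aside $o(n^{5/2})$ cells.

### 5.1. First moments

Consider sets $S$ with given values $k,J,\xi$ of $|S|,J(S),\xi(S)$, and put $v=(k+\xi)/2$. Let $Q\ge3k$.

An optimal chart has at most $J$ components, each with $\chi\le1$. By (2), its number $N$ of vertices is at most $k/2+3J/2$. Also $N\le Q$.

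The set $S$ is determined by the shape of this chart and a map from its vertices to $[n]$ with image of size $v$. The number of these maps is at most
$$N^{2(N-v)}n^v\le Q^{3J-\xi}n^v.$$
By Lemma 3(b), the expected number of such sets in $Y$ is at most
$$(c/c_0)^k\,Q^{CJ}\,(\sqrt n/Q)^\xi\tag{9}$$
for an absolute constant $C$.

Put $M'=\lfloor\log^7n\rfloor$ and $L=\log(\sqrt n/(3M'))$. Define
$$\eta=\frac{\log(c_0/c)}L,\qquad\delta=\frac{(C+4)\log3M'}L,\qquad F(S)=\xi(S)-\eta|S|+\delta J(S).$$

**Lemma 7.** *A.a.s. the following hold.*

(a) *Every $S\subseteq Y$ with $1\le|S|\le M'$ has $F(S)>0$.*

(b) *At most $n^{2.1}$ such sets have $F(S)\le4.2$.*

(c) *The closed surfaces in $Y$ with $\chi=\xi=0$ have total size at most $\Lambda$.*

*Proof.* With $Q=3M'$, expression (9) equals $Q^{-4J}e^{LF}$. There are at most $Q^3$ triples $(k,J,v)$. So for $a\ge0$, the expected number of sets with $F\le a$ is at most $n^{a/2}/Q$. This gives (a) and (b).

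For (c), use (9) with $Q=3k$, together with the bound $J=O(\sqrt k\log2k)$ from Lemma 1. As in (8), the expected total size is bounded. ∎

Fix a complex $Y$ satisfying Lemma 7 and having $\Theta(n^{5/2})$ cells. The rest of the proof is deterministic.

**Lemma 8.** *Let $S\subseteq Y$ be connected, with $1\le|S|\le M$. Suppose it has a gluing with $b$ free sides that matches sides only over edges of degree 2. Then, uniformly in $S$,*
$$\delta J(S)-\eta|S|\le o(1)\,(1+b).$$

*Proof.* Let $k=|S|$, and let $g$ be the genus of the gluing. Since $S$ is connected, a component without boundary must be the whole gluing. So there is at most one sphere, and there are at most $b+1$ components. By Lemma 1,
$$\delta J-\eta k\le\delta(b+2)+O(\delta\Lambda\sqrt{gk})-\eta k\le\delta(b+2)+O(\delta^2\Lambda^2g/\eta)\le o(1)(1+b+g).$$
By (2),
$$\xi\le2(V+b)-k=2\chi+b\le2\bigl(2(b+1)-g\bigr)+b=4+5b-2g.$$
Now $F(S)>0$ forces $g=O(1+b)$, which proves the lemma. ∎

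In particular, a closed surface of size at most $M$ satisfies
$$0<F\le\xi+o(1),\qquad\xi\le2\chi.\tag{10}$$

### 5.2. Setting cells aside

As long as the complex contains a closed surface with $\chi=2$ and at most $M$ cells, delete one cell of that surface. The boundary of the deleted cell is null-homotopic in the rest of the sphere, so $\pi_1$ is unchanged. Call the final complex $Y'$. By (10) and Lemma 7(b), at most $n^{2.1}$ cells were deleted.

Let $T_0$ be the union of the closed surfaces in $Y'$ with $\chi\le0$ and at most $M$ cells. Since $\xi$ is an integer, (10) shows that these surfaces all have $\chi=\xi=0$. Thus $|T_0|\le\Lambda$.

We now enlarge a set $T$, starting from $T=T_0$. At each stage, $Z$ is the set of edges of $T$, and $u,w,y$ refer to this $Z$. For $S\subseteq Y'\setminus T$, let $\nu(S)$ be the dimension of the space of rational 2-chains on $S$ whose boundary is supported on $Z$.

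Call such an $S$ *bad* if it is connected, $1\le|S|\le M$, and
$$u(S)-w(S)-\tfrac34y(S)+2\nu(S)-\eta|S|+\delta J(S)\le\tfrac1{10}.\tag{11}$$
As long as a bad set exists, add one to $T$.

**Lemma 9.** *The final set $T$ has at most $M'(n^{2.1}+\Lambda)$ cells.*

*Proof.* Let $\beta_2$ denote the second rational Betti number, and define
$$\Psi(A)=2E(A)-3|A|+2\beta_2(A)-\eta|A|+\delta J(A).$$
This function is additive over clusters. For connected $A$, the Euler–Poincaré formula gives $v(A)-E(A)+|A|\le1+\beta_2(A)$. Hence
$$F(A)\le\Psi(A)+2.\tag{12}$$

Suppose that a bad set $S$ is added and shares edges with the clusters $A_1,\dots,A_j$ of $T$. Here $0\le j\le y(S)\le3M$. The new cluster is $A=S\cup\bigcup A_i$.

Restricting a 2-cycle of $A$ to $S$ gives a chain whose boundary is supported on $Z$. So $\beta_2(A)\le\sum\beta_2(A_i)+\nu(S)$. Using (1), (3) and (11), we get
$$\Psi(A)-\sum_i\Psi(A_i)\le\tfrac1{10}-\tfrac14y(S)+4\delta y(S)\le\tfrac1{10}-\tfrac j5.\tag{13}$$

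Let $s(A)$ be the number of bad sets that have been incorporated in a cluster $A$. The initial clusters satisfy $\Psi(A)\le6|A|$. Induction using (13) gives
$$\Psi(A)\le6|A\cap T_0|+\tfrac15-\tfrac1{10}s(A).\tag{14}$$

We claim that every cluster always has at most $100\Lambda M$ cells. This holds initially. If it holds before an addition, the new cluster $A$ has at most $M+300\Lambda M^2\le M'$ cells, so $F(A)>0$. Then (12) and (14) give $s(A)\le60\Lambda+22$. Hence $|A|\le\Lambda+Ms(A)\le100\Lambda M$, proving the claim.

At most $\Lambda$ final clusters meet $T_0$. By (12) and (14), every other final cluster has $F\le2.2$. By Lemma 7(b), there are at most $n^{2.1}$ of these. ∎

### 5.3. Verifying the hypotheses

Take the final $T$ and $Z$, and put $R=Y'\setminus T$. No subset of $R$ is bad.

**Lemma 10.** *Every $S\subseteq R$ with $|S|\le M$ has $\nu(S)=0$.*

*Proof.* Take an inclusion-minimal counterexample $S$. Then $S$ is connected, $\nu(S)=1$, and the corresponding chain $\alpha$ is nonzero on every cell of $S$. In particular $u(S)=0$.

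Match all pairs of slots over degree-2 edges outside $Z$. This leaves at most $3w+y$ free sides. Since $S$ is not bad, Lemma 8 gives
$$2-w-\tfrac34y+o(1)(1+3w+y)>\tfrac1{10}.$$
For large $n$, this forces $w+\frac34y<2$. Thus $w\le1$ and $y\le2$.

The boundary of $\alpha$ is now a 1-cycle supported on at most two edges of a simple graph, so it is zero. Hence no edge of $S$ has degree 1, and any edge of $S$ in $Z$ has degree 2.

If $w=1$, exactly one edge of $S$ has odd degree. This is impossible, because the edges of odd degree form a cycle modulo 2. Therefore $S$ is a closed surface.

This surface carries the nonzero rational cycle $\alpha$, so it is orientable. Thus $\chi(S)=2$ or $\chi(S)\le0$. The first case contradicts the construction of $Y'$. The second gives $S\subseteq T_0$, also a contradiction. ∎

By Lemma 10 and the failure of (11), every nonempty connected $S\subseteq R$ with $|S|\le M$ satisfies
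$$u(S)-w(S)-\tfrac34y(S)>\eta|S|-\delta J(S).$$
Summing over clusters proves (H1).

Suppose that $S\subseteq R$ is a closed surface with at most $M$ cells and no edge in $Z$. Then $u=w=y=\nu=0$, and Lemma 8 gives $\delta J(S)-\eta|S|\le o(1)$. So $S$ is bad, which is impossible. This proves (H2).

### 5.4. Conclusion

By Lemma 9, only $o(n^{5/2})$ cells of $Y$ lie outside $R$. Hence $|R|>\binom n2$.

Suppose that $\pi_1(Y')$ has finite order $h$. Its universal cover has $h\binom n2$ edges and $h|R|$ cells lying over $R$. The boundaries of these cells are therefore linearly dependent. This gives a nonzero integral 2-cycle supported on lifts of $R$, contradicting Corollary 5(b).

Thus $\pi_1(Y)\cong\pi_1(Y')$ is infinite. Together with the upper bound of [LP], this proves Theorem A. ∎
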